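\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Bignorm}[1]{\Bigl\lVert#1\Bigr\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\term}[1]{{\textit{\textbf{#1}}}}

\numberwithin{equation}{section}

\def\iA{\mathcal A}
\def\iL{\mathcal L}
\def\iM{\mathcal M}
\def\iR{\mathcal R}
\def\iS{\mathfrak S}
\def\CC{\mathbb C}
\def\eps{\varepsilon}

\DeclareMathOperator{\dist}{dist}

\begin{document}

\baselineskip=18pt

\title[Transitive operators and subsymmetric bases]
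      {Transitive operators on spaces\\ with subsymmetric bases}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  An operator on a Banach space is called transitive if it has no
  non-trivial closed invariant subspaces. We show that a separable
  real or complex Banach space carries a quasinilpotent transitive
  operator whenever it has a complemented subspace with a subsymmetric
  basis. It suffices that the basis be unconditional and subsymmetric
  along a sequence of large finite sets. Thus the invariant subspace
  problem and the transitive algebra problem have negative answers on
  every space with a symmetric basis, on every separable rearrangement
  invariant function space, and on the spaces of Tsirelson and
  Schlumprecht. Moreover, one and the same matrix is transitive with
  respect to every subsymmetric basis.
\end{abstract}

\maketitle

\section{Introduction}

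Let $X$ be an infinite-dimensional Banach space over the real or
complex scalars, and let $\iL(X)$ denote its algebra of bounded
operators. An operator, or an algebra of operators, is
\term{transitive} if $\{0\}$ and $X$ are its only closed invariant
subspaces. The \term{invariant subspace problem} for $X$ asks whether
every operator on $X$ is intransitive. The \term{transitive algebra
  problem} asks whether every transitive subalgebra of $\iL(X)$ is
dense in the weak operator topology (WOT); see~\cite{Radjavi:73}. A
transitive operator answers both questions in the negative. Rosenthal
and Troitsky~\cite{Rosenthal:05} proved that a transitive algebra on
any complex Banach space is WOT-dense if it is strictly
semi-transitive, or if it has no non-trivial invariant operator
ranges. Without hypotheses of this kind the answer depends on the
space, and it is this dependence that concerns us here.

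The first transitive operators were found by Enflo~\cite{Enflo:87} and
Read~\cite{Read:84}. Read went on to construct them on $\ell_1$ and
$c_0$ \cite{Read:85,Read:89}, and Grivaux and
Roginskaya~\cite{Grivaux:14} on a large class of non-reflexive spaces.
On the other hand, there are no transitive operators on the
Argyros--Haydon space~\cite{Argyros:11}, nor on the reflexive space of
Argyros and Motakis~\cite{Argyros:14}. Hilbert space was settled only
in 2026: the transitive algebra problem by OpenAI~\cite{OpenAI:26},
and the invariant subspace problem by Claude~\cite{Claude:26}. The
latter construction is presented in~\cite{Chen:26}; it was carried
over to real Hilbert space in~\cite{Real:26}, and to $L_p$ for
$1<p<\infty$ by Mathur and Gupta~\cite{Mathur:26}.

We show that an $L_p$ structure is not needed for this phenomenon, and
that a little symmetry suffices. Recall that a basis is
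\term{subsymmetric} if it is unconditional and equivalent to each of
its subsequences. In Section~\ref{sec:matrix} we construct an infinite
real matrix~$T$, without reference to any Banach space, and prove that
it is transitive with respect to every fundamental and total
biorthogonal system on which certain increasing rearrangements are
uniformly bounded. In Section~\ref{sec:spaces} we deduce our main
result, Theorem~\ref{t:main}: \emph{a separable Banach space carries a
  quasinilpotent transitive operator as soon as it has a complemented
  subspace with a subsymmetric basis, or merely a locally subsymmetric
  one.} Nothing is assumed about the complement. The theorem covers
all spaces with a symmetric basis and all separable rearrangement
invariant function spaces. It also covers reflexive spaces which
contain no $\ell_p$ at all, such as those of Tsirelson and
Schlumprecht.

From~\cite{Claude:26}, as expounded in~\cite{Chen:26,Mathur:26}, we
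take the idea of a tower of cyclic nilpotent matrices, each close to a
direct sum of copies of its predecessor. We also take the two demands
made of such a tower, called Split and Reach there: polynomials should
act independently on two copies, which is achieved with a rescaled
power of the new matrix, and they should lead from one copy to the
other. In those papers the proof ends by averaging over all the
copies, which relies on the norm being an $\ell_p$-sum at every level.
We replace the averaging by a coordinatewise estimate, which makes
sense in any lattice norm. To obtain it, we let the polynomial depend
on the vector in a Lipschitz way. This calls for a new division lemma
and a new way of building the tower, both given in
Section~\ref{sec:prelim}, and for a different embedding of each level
into the next. No results of the 2026 papers are used in the proofs.

\section{Preliminaries}\label{sec:prelim}

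All spaces in this section are complex and finite-dimensional. We
begin with a lemma on approximate division of truncated polynomials.
On any normed space we use the cut-off functions
\begin{displaymath}
  \kappa_R(v)=\min\bigl\{1,\max\{0,2-\norm{v}/R\}\bigr\},\qquad R>0.
\end{displaymath}

\begin{lemma}[Division Lemma]\label{l:division}
  Let $0\leq 2a\leq N<Q$ be integers, and let $\iA=\CC[z]/(z^Q)$, with
  any norm. Suppose that $\psi\colon\iA\to z^N\iA$ is a Lipschitz map
  whose support is compact and disjoint from~$z^a\iA$. Then for every
  $\delta>0$ there is a compactly supported Lipschitz map
  $\alpha\colon\iA\to z\iA$ such that $v\mapsto\alpha(v)v-\psi(v)$ has
  supremum norm and Lipschitz constant at most~$\delta$.
\end{lemma}

\begin{proof}
  We use induction on~$a$. If $a=0$ then $\psi=0$, and we take
  $\alpha=0$. Let $a\geq 1$. Write each $v\in\iA$ as $v=u+z^{a-1}w$,
  where the polynomials $u$ and $w$ have degrees less than $a-1$ and
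  $Q-a+1$, respectively. They depend linearly on~$v$. On the support
  of $\psi$ we cannot have both $u=0$ and $w(0)=0$. By compactness
  there is $c>0$ such that, on this support, $\norm{u}\leq 2c$ implies
  $\abs{w(0)}\geq c$; in particular, $w$ is then invertible in~$\iA$.

  Since $N\geq 2a$, we may write $\psi=z^{2a-2}\psi_0$, where
  $\psi_0\colon\iA\to z\iA$ is Lipschitz and has the same support
  as~$\psi$. Put $g(v)=\kappa_c(u)\psi_0(v)w^{-2}$, with the value
  zero off the support of $\kappa_c(u)\psi_0(v)$. As $w^{-2}$ is a
  smooth function of $v$ near this compact set, $g$ is a compactly
  supported Lipschitz map into~$z\iA$. For $0<\theta\leq c/2$ let
  \begin{displaymath}
    \alpha_1(v)=\kappa_\theta(u)g(v)(z^{a-1}w-u).
  \end{displaymath}
  Then
  \begin{displaymath}
    \alpha_1(v)v=\kappa_\theta(u)g(v)(z^{2a-2}w^2-u^2)
    =\kappa_\theta(u)\psi(v)-\kappa_\theta(u)u^2g(v).
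  \end{displaymath}
  By scaling, the map $u\mapsto\kappa_\theta(u)u^2$ has supremum norm
  $O(\theta^2)$ and Lipschitz constant $O(\theta)$. Since $g$ does not
  depend on~$\theta$, we can fix $\theta$ so that the last term has
  supremum norm and Lipschitz constant at most $\delta/2$.

  The map $\bigl(1-\kappa_\theta(u)\bigr)\psi(v)$ vanishes when
  $\norm{u}<\theta$, so its support is disjoint from $z^{a-1}\iA$. The
  induction hypothesis, applied to this map and $\delta/2$, provides a
  map~$\alpha_2$. Take $\alpha=\alpha_1+\alpha_2$.
\end{proof}

From now on $K=\CC^I$, where $I$ is a finite set with at least two
elements, and all such spaces carry the supremum norm. A \term{block}
on $K$ is a real nilpotent matrix with a cyclic vector. The next lemma
joins two copies of a block into a single block. It will be important
that the number of extra coordinates does not depend on the accuracy.

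\begin{lemma}\label{l:join}
  Let $t$ be a block on~$K$. Put $q=\dim K$, $a=2q^2+q$, $N=2a$,
  $Q=N+q$, and $\iA=\CC[z]/(z^Q)$. For each $0<h<1$ there is a linear
  identification of $\iA$ with $K\oplus K\oplus\CC^{N-q}$, taking real
  polynomials to real vectors, with the following properties.
  \begin{enumerate}
  \item\label{i:ideals} $z^a\iA\subseteq 0\oplus K\oplus\CC^{N-q}$ and
    $z^N\iA=0\oplus K\oplus 0$.
  \item\label{i:limits} Let $S_h$ and $Y_h$ be the matrices of
    multiplication by $z$ and by $h^{1-2q}z^q$. Then
    $S_h\to t\oplus t\oplus 0$ and $Y_h\to t\oplus 0\oplus 0$ as
    $h\to 0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  After a fixed real change of basis in $K$, we may assume that $t$
  moves each basis vector to the next one and annihilates the last.
  Let $\zeta=z/h^2$, so that $S_h$ and $Y_h$ are the multiplications
  by $h^2\zeta$ and $h\zeta^q$. Put
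  \begin{displaymath}
    e_i=z^i,\quad f_i=h^{-2Q}z^{N+i}\quad(0\leq i<q),
  \end{displaymath}
  \begin{displaymath}
    g_k=\zeta^k-h\zeta^{k-q+1}\quad(q\leq k<a),\qquad
    g_k=\zeta^k\quad(a\leq k<N).
  \end{displaymath}
  There is one polynomial of each degree less than $Q$ here, so these
  form a basis of~$\iA$. Identify $(e_i)$, $(f_i)$, and $(g_k)$ with
  the bases of the three summands. Then (\ref{i:ideals}) is clear.

  We claim that for $k\geq 2q^2$ the coordinates of $\zeta^k$ stay
  bounded as $h\to 0$. This is evident if $a\leq k<N$ or $k\geq Q$. If
  $N\leq k<Q$ then $\zeta^k=h^{2Q-2k}f_{k-N}$. If $2q^2\leq k<a$,
  write $k=n(q-1)+i$ with $1\leq i\leq q-1$. Then $n\geq 2q>2i$, and
  \begin{displaymath}
    \zeta^k=\sum_{j=0}^{n-1}h^jg_{k-j(q-1)}+h^{n-2i}e_i.
  \end{displaymath}
  This proves the claim. It follows that $\zeta^jg_k$ has bounded
  coordinates for all $j\geq 0$ and all~$k$. Indeed, it equals
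  $g_{k+j}$ if $k+j<a$, and otherwise it involves only powers of
  $\zeta$ with exponents at least $a-q+1>2q^2$. Hence the coordinates
  of $S_hg_k$ and $Y_hg_k$ tend to zero.

  On the span of the $f_i$ we have $S_h=t$ and $Y_h=0$. Finally,
  $S_he_i=e_{i+1}$ for $i<q-1$, while
  \begin{displaymath}
    S_he_{q-1}=h^{2q}g_q+h^{2q-1}e_1,\qquad
    Y_he_i=S_he_i+h^{2i+1}g_{q+i}\quad(0\leq i<q).
  \end{displaymath}
  This proves~(\ref{i:limits}).
\end{proof}

Moduli of vectors and matrices, as well as inequalities between them,
are understood entrywise. We write $J$ for a square matrix, of any
size, all of whose entries are~$1$. A non-negative matrix $B$
\term{controls} a map $\psi\colon K\to K$ if
\begin{displaymath}
  \abs{\psi(v_1)-\psi(v_2)}\leq B\abs{v_1-v_2}
  \quad\text{for all }v_1,v_2\in K.
\end{displaymath}
A map with Lipschitz constant $\delta$ is controlled by~$\delta J$. If
$\psi$ is bounded and controlled by~$B$, then
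\begin{equation}\label{eq:cutoff}
  \kappa_R\psi\text{ is controlled by }
  B+R^{-1}\bigl(\sup\norm{\psi}\bigr)J.
\end{equation}
Two maps are \term{$\eps$-close} if their values differ in norm by at
most $\eps$ on the ball $\norm{v}\leq 1/\eps$.

A \term{rule} for a block $t$ is a compactly supported Lipschitz map
$\alpha\colon K\to t\CC[t]$. Its \term{output} is the map
$v\mapsto\alpha(v)v$. The rule has \term{bounds} $(A,B)$ if
$\abs{\alpha(v)}\leq A$ for all $v$ and $B$ controls the output. Every
rule has some bounds.

Consider a space $K'=K^M\oplus\CC^p$, and let $v(1),\dots,v(M)$ be the
components of $v\in K'$ in the $M$ copies of~$K$. For a matrix or a
map $\psi\colon K\to K$, let $\psi'\colon K'\to K'$ be given by
$\psi'(v)(s)=\psi(v(s))$. For a matrix $G$ on $K$, define a matrix
$G^\sharp$ on $K'$ by
\begin{displaymath}
  (G^\sharp v)(1)=0,\qquad(G^\sharp v)(s)=Gv(s-1)\quad(2\leq s\leq M).
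\end{displaymath}
In both cases the component in $\CC^p$ is set equal to zero. We can
now state the only result of this section that will be needed later.

\begin{proposition}\label{p:stage}
  For $q\geq 2$ and $M=2^r$ with $r\geq 1$ there is an integer
  $p=p(q,M)\geq 1$ with the following property. Suppose that we are
  given a block $t$ on a space $K$ of dimension~$q$, finitely many
  rules for $t$ together with their bounds, finitely many matrices
  on~$K$, and $\eps>0$. Then there is a block $t_1$ on
  $K'=K^M\oplus\CC^p$ such that
  \begin{enumerate}
  \item\label{i:near} $\abs{t_1-t'}\leq\eps J$;
  \item\label{i:split} for each given rule, with output $\psi$ and
    bounds $(A,B)$, there is a rule for $t_1$ with bounds
    $(A'+\eps J,B'+\eps J)$ whose output is $\eps$-close to~$\psi'$;
  \item\label{i:reach} for each given matrix $G$ there is a rule for
    $t_1$ whose output is $\eps$-close to $G^\sharp$ and is controlled
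    by $\abs{G^\sharp}+\eps J$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  First let $M=2$. We take $p=N-q$ and $t_1=S_h$ from
  Lemma~\ref{l:join}. Then (\ref{i:near}) holds for small~$h$.

  Let $\alpha$ be one of the given rules. Write $\alpha(v)=f_v(t)$,
  where $f_v$ is a polynomial of degree less than $q$ with $f_v(0)=0$.
  Its coefficients are bounded Lipschitz functions of~$v$. Fix
  $R\geq 1/\eps$ with $R^{-1}\sup\norm{\psi}\leq\eps/2$, and let
  \begin{displaymath}
    \alpha_h(v)=\kappa_R(v)\bigl(f_{v(1)}(Y_h)+f_{v(2)}(S_h-Y_h)\bigr),
    \qquad v\in K'.
  \end{displaymath}
  This is a rule for~$S_h$. By Lemma~\ref{l:join}(\ref{i:limits}), it
  differs from
  \begin{displaymath}
    \alpha_0(v)=\kappa_R(v)\bigl(\alpha(v(1))\oplus\alpha(v(2))\oplus 0\bigr)
  \end{displaymath}
  by a finite sum of fixed compactly supported Lipschitz functions
  multiplied by matrices which tend to zero with~$h$. Hence
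  $\alpha_h\to\alpha_0$ uniformly, and both the supremum norm and the
  Lipschitz constant of $\alpha_h(v)v-\alpha_0(v)v$ tend to zero. Now
  $\abs{\alpha_0(v)}\leq A'$ and $\alpha_0(v)v=\kappa_R(v)\psi'(v)$.
  In view of~(\ref{eq:cutoff}), this gives (\ref{i:split}) for
  small~$h$. Fix an $h$ which works for (\ref{i:near}) and for all the
  given rules.

  Let $G$ be one of the given matrices, and let
  $\Lambda=1+\norm{G}/\eps$. Define $\chi\colon\CC\to\CC$ by
  \begin{displaymath}
    \chi(\rho e^{i\vartheta})=
    e^{i\vartheta}\min\bigl\{\max\{\rho-\eps/2,0\},\Lambda\bigr\},
    \qquad\rho\geq 0.
  \end{displaymath}
  This function is bounded and $1$-Lipschitz, it vanishes near zero,
  and it moves the points of modulus at most $\Lambda$ by at most
  $\eps/2$. Applying $\chi$ coordinatewise, put
  \begin{displaymath}
    \varphi(v)=\kappa_R(v)\bigl(0,\chi(Gv(1)),0\bigr),\qquad v\in K'.
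  \end{displaymath}
  For large $R$ this map is within $\eps/2$ of $G^\sharp$ on the ball
  of radius $1/\eps$, and it is controlled by
  $\abs{G^\sharp}+(\eps/2)J$. Its support is compact and misses the
  subspace $v(1)=0$. By Lemma~\ref{l:join}(\ref{i:ideals}), the
  Division Lemma applies to~$\varphi$, and with $\delta=\eps/2$ it
  yields~(\ref{i:reach}).

  Now let $M>2$. By induction we may apply the proposition with $M/2$
  and $\eps/3$. We get a block $t_0$ on a space $K_0$, rules as
  in~(\ref{i:split}), and for each $G$ a rule $\beta$ as
  in~(\ref{i:reach}). Denote the matrix $G^\sharp$ on $K_0$ by~$G_0$.
  Let $H$ be the matrix on $K_0$ which acts as $G$ from the last copy
  of $K$ to the first one and has no other non-zero entries. Apply the
  case of two copies to~$t_0$, all these rules, the matrices~$H$, and
  $\eps/3$. The resulting space contains $M$ copies of~$K$, which we
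  number consecutively. An $\eps/3$-close approximation remains one
  under the operation $\psi\mapsto\psi'$, and $J'\leq J$. So the
  errors simply add up, and (\ref{i:near}) and (\ref{i:split}) follow.
  Finally, $G^\sharp=G_0'+H^\sharp$ and
  $\abs{G^\sharp}=\abs{G_0}'+\abs{H^\sharp}$, where the right-hand
  sides refer to the two copies of~$K_0$. Therefore the sum of the
  rules obtained from $\beta$ and from $H$ satisfies~(\ref{i:reach}).
\end{proof}

\section{A universal transitive matrix}\label{sec:matrix}

We first describe the index set of the matrix. Let $I_0=\{1,2\}$.
Given a finite linearly ordered set~$I_n$, put $K_n=\CC^{I_n}$, and
define a weight $w_n$ and choose a power of two $M_n$ so that
\begin{equation}\label{eq:wM}
  w_n\abs{I_n}=2^{-n}\qquad\text{and}\qquad M_nw_n\geq 2^n.
\end{equation}
Let $I_{n+1}$ consist of $M_n$ successive copies of~$I_n$, followed by
a set $P_n$ of $p(\abs{I_n},M_n)$ elements. Thus $K_{n+1}$ is the
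space $K_n'$ of Proposition~\ref{p:stage}. Let $L_n\subseteq I_{n+1}$
be the union of the first $M_n-1$ copies. We define $\Gamma$ to be the
disjoint union of the sets
\begin{displaymath}
  I_0,\ L_0,\ P_0,\ L_1,\ P_1,\ \dots,
\end{displaymath}
and put $U_n=I_0\cup\bigcup_{m<n}(L_m\cup P_m)$. A function on $L_n$
or $P_n$, extended by zero, will be viewed both as a vector in
$K_{n+1}$ and as a function on~$\Gamma$. For $x\in\CC^\Gamma$ let
$d_nx$ be the restriction of $x$ to~$L_n$.

Define linear maps $R_n\colon\CC^\Gamma\to K_n$ as follows: $R_0x$ is
the restriction of $x$ to~$I_0$, the vector $R_{n+1}x$ agrees with $x$
on~$P_n$, and
\begin{equation}\label{eq:R}
  (R_{n+1}x)(s)=R_nx+\frac{(d_nx)(s)}{2^sw_n},\qquad 1\leq s\leq M_n.
\end{equation}
Note that $(R_{n+1}x)(M_n)=R_nx$. The vector $R_nx$ depends only on
the restriction of $x$ to~$U_n$, and $R_n$ maps $\CC^{U_n}$
bijectively onto~$K_n$. The inverses $\Theta_n\colon K_n\to\CC^{U_n}$
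satisfy
\begin{equation}\label{eq:Theta}
  \Theta_{n+1}v=\Theta_nv(M_n)+\Delta_nv+v|_{P_n},
\end{equation}
where $\Delta_nv$ is the function on $L_n$ given by
\begin{displaymath}
  (\Delta_nv)(s)=2^sw_n\bigl(v(s)-v(M_n)\bigr).
\end{displaymath}

A \term{spread} is a map $\pi$, defined on a subset $D$ of
$\bigcup_nL_n$, which for every $n$ is a strictly increasing map of
$D\cap L_n$ into~$L_n$. For any injective partial map $\pi$ we write
$V_\pi$ for the matrix with ones in the positions
$(\pi(\gamma),\gamma)$ and zeros elsewhere. A $\Gamma\times\Gamma$
matrix is \term{elementary} if it is a matrix unit or equals $V_\pi$
for a (possibly empty) spread~$\pi$. Let $\iS$ consist of all sums
$\sum_kc_kV_k$ with $V_k$ elementary and $\sum_k\abs{c_k}<\infty$,
normed by the infimum of $\sum_k\abs{c_k}$ over such representations.
Products of elementary matrices are elementary, so $\iS$ is a Banach
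algebra.

\begin{theorem}\label{t:matrix}
  There is a real matrix $T$, quasinilpotent in~$\iS$, with the
  following property. Let $(u_\gamma,u_\gamma^*)_{\gamma\in\Gamma}$ be
  a biorthogonal system in a complex Banach space $X$ such that the
  $u_\gamma$ have dense span and the $u_\gamma^*$ separate points.
  Suppose that there is $C\geq 1$ such that
  $\norm{u_\gamma},\norm{u_\gamma^*}\leq C$ for all $\gamma$, and
  \begin{equation}\label{eq:spread}
    \Bignorm{\sum_{\gamma\in D}\mu_\gamma u_\gamma^*(x)u_{\pi(\gamma)}}
    \leq C\norm{x}
  \end{equation}
  whenever $x\in X$, $\abs{\mu_\gamma}\leq 1$, and $\pi$ is a spread
  with finite domain~$D$. Then $T$ is the matrix of a quasinilpotent
  transitive operator on~$X$.
\end{theorem}

Suppose that $X$ is as in the theorem. We identify $x\in X$ with the
function $\gamma\mapsto u_\gamma^*(x)$, and note that
$\norm{x}\leq C\norm{x}_1$ for finitely supported~$x$.
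By~(\ref{eq:spread}) and the density of the finitely supported
vectors, every elementary matrix acts on $X$ with norm at most~$C^2$.
Hence matrix multiplication defines a bounded homomorphism of $\iS$
into~$\iL(X)$. Put
\begin{displaymath}
  \tau_b(x)=\dist\bigl(x,\CC^{U_b}\bigr),
\end{displaymath}
so that $\tau_b(x)$ decreases to zero for every $x\in X$.

For a matrix $B$ on $K_n$ let
\begin{displaymath}
  \norm{B}_*=\min\Bigl\{\sum_\pi c_\pi\Bigm|
  c_\pi\geq 0,\ \abs{B}\leq\sum_\pi c_\pi V_\pi\Bigr\},
\end{displaymath}
where $\pi$ runs over the strictly increasing partial maps of $I_n$
into itself. This norm is monotone in~$\abs{B}$, and
$\norm{J}_*\leq\abs{I_n}^2$. If $\sigma$ is a strictly increasing
partial map of $\{1,\dots,M_n\}$ into itself, then the matrix on
$K_{n+1}$ which acts as $B$ from each copy $s$ in the domain of
$\sigma$ to the copy $\sigma(s)$ has norm at most~$\norm{B}_*$. In
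particular,
\begin{equation}\label{eq:amplify}
  \norm{B'}_*\leq\norm{B}_*\qquad\text{and}\qquad
  \norm{B^\sharp}_*\leq\norm{B}_*.
\end{equation}
The next lemma converts coordinatewise estimates into estimates in~$X$.

\begin{lemma}\label{l:dominate}
  Let $x\in X$ and $c>0$. For every $n\geq b$ let $g_n$ be a function
  on $L_n$ such that $\abs{g_n}\leq B_n\abs{d_nx}$, where $B_n$ is a
  non-negative matrix on $K_{n+1}$ with $\norm{B_n}_*\leq c$. Then
  $\sum_{n\geq b}g_n$ converges in $X$, and its norm is at most
  $Cc\,\tau_b(x)$.
\end{lemma}

\begin{proof}
  Consider first a finite sum $g=\sum_{n=b}^Ng_n$. Each $B_n/c$ is
  dominated by a convex combination of matrices of increasing partial
  maps, and we may discard the entries of these outside
  $L_n\times L_n$. Choose one of the maps for each $n$ independently,
  with the coefficients as probabilities. Every such choice is a
  spread, so $\abs{g}\leq c\sum_\pi\theta_\pi V_\pi\abs{x}$ for some
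  convex combination of spreads with domains in
  $L_b\cup\dots\cup L_N$. Multiplying each summand coordinatewise by
  the ratio of $g$ to the right-hand side (with $0/0=0$), we get
  $g=c\sum_\pi\theta_\pi y_\pi$ with $\abs{y_\pi}\leq V_\pi\abs{x}$.
  Now (\ref{eq:spread}) gives $\norm{g}\leq Cc\norm{x}$. Subtracting a
  vector in $\CC^{U_b}$ from $x$ does not affect the hypothesis, so in
  fact $\norm{g}\leq Cc\,\tau_b(x)$. Applied with larger values
  of~$b$, this estimate also shows that the series converges.
\end{proof}

We turn to the construction of~$T$. For a matrix $A$ on $K_n$ and
$m>n$, let $A^{[m]}$ be the matrix on $K_m$ obtained by repeating the
operation $A\mapsto A'$. Define a $\Gamma\times\Gamma$ matrix
$\rho_n(A)$ by
\begin{equation}\label{eq:rho}
  \rho_n(A)x=\Theta_nAR_nx+\sum_{m\geq n}A^{[m+1]}d_mx.
\end{equation}
The terms on the right act on the disjoint sets
$U_n,L_n,L_{n+1},\dots$, and each depends multiplicatively on~$A$. If
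$A$ is a matrix unit then the sum over $m$ is given by a spread,
because the copies of $I_n$ are disjoint intervals of~$I_{m+1}$. Thus
$\rho_n$ is a (non-unital) homomorphism into~$\iS$. It follows from
(\ref{eq:R}) and~(\ref{eq:Theta}) that
$\Theta_{n+1}A'R_{n+1}x=\Theta_nAR_nx+A'd_nx$, that is,
\begin{equation}\label{eq:consistent}
  \rho_{n+1}(A')=\rho_n(A).
\end{equation}

Let $j\leq n$ and $i,k\in I_j$. The set $I_n$ contains
$\nu=M_j\cdots M_{n-1}$ copies of~$I_j$. For $v\in K_n$ let
$\lambda_n(v)$ be the average of $v$ over the $\nu$ copies of~$i$, and
let $e_n\in K_n$ be the indicator function of the $\nu$ copies of~$k$.
The matrices
\begin{displaymath}
  G_nv=\lambda_n(v)e_n,
\end{displaymath}
one for each triple $(j,i,k)$, will be called the \term{test matrices}
on~$K_n$. Each of them is $1/\nu$ times a sum of $2\nu-1$ matrices of
increasing partial maps: for $\abs{r}<\nu$, send the $l$-th copy of
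$i$ to the $(l+r)$-th copy of~$k$. Therefore
\begin{equation}\label{eq:test}
  \norm{G_n}_*\leq 2.
\end{equation}

We now choose, by induction, a block $t_n$ on~$K_n$ and a finite
family $\iR_n$ of rules for~$t_n$, each with specified bounds. Let
$t_0$ be any block and $\iR_0=\emptyset$. Suppose that $t_n$ and
$\iR_n$ have been chosen, and put $T_n=\rho_n(t_n)$. The values of the
rules in $\iR_n$ have the form $f(t_n)$, where $f$ ranges over a
bounded set $\mathcal F_n$ of polynomials of degree less than
$\abs{I_n}$ without constant term. Also, $T_n^{\abs{I_n}}=0$. So there
is $\eta_n>0$ such that every $S\in\iS$ with
$\norm{S-T_n}_\iS\leq\eta_n$ satisfies
\begin{equation}\label{eq:eta}
  \bigl\lVert S^{\abs{I_n}}\bigr\rVert_\iS\leq 2^{-n\abs{I_n}}
  \quad\text{and}\quad
  \norm{f(S)-f(T_n)}_\iS\leq 2^{-n}\text{ for all }f\in\mathcal F_n.
\end{equation}
Choose $\eps_n>0$ so small that
\begin{enumerate}
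\item[(a)] $\eps_n\abs{I_{n+1}}^2\leq 2^{-n}$;
\item[(b)] $\norm{R_{n+1}x}\leq 1/\eps_n$ whenever
  $\norm{x}_\infty\leq 1$;
\item[(c)] $\norm{\Theta_{n+1}v}_1\leq 2^{-n}$ whenever
  $\norm{v}\leq\eps_n$;
\item[(d)] $\norm{\rho_{n+1}(A)}_\iS\leq
  2^{-n-1}\min\{\eta_0,\dots,\eta_n\}$ whenever $\abs{A}\leq\eps_nJ$.
\end{enumerate}
Apply Proposition~\ref{p:stage} to~$t_n$, the family~$\iR_n$, the test
matrices on~$K_n$, and~$\eps_n$. Let $t_{n+1}$ be the resulting block,
and let $\iR_{n+1}$ consist of the rules given by (\ref{i:split})
and~(\ref{i:reach}), with the bounds stated there; in~(\ref{i:reach})
we take any valid first bound. The rule given by~(\ref{i:split}) will
be called the \term{successor} of the rule it comes from.

By (\ref{eq:consistent}) and~(d), the real matrices $T_n$ converge
in~$\iS$. Let $T$ be their limit. Then $\norm{T-T_n}_\iS\leq\eta_n$,
so (\ref{eq:eta}) holds with $S=T$ for every~$n$. In particular, $T$
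is quasinilpotent.

\begin{proof}[Proof of Theorem~\ref{t:matrix}]
  It remains to prove that $T$ is transitive on~$X$. Let
  $\iM\neq\{0\}$ be a closed invariant subspace, and fix $x\in\iM$
  with $0<\norm{x}_\infty\leq 1$. Fix also $j\geq 0$ and $i,k\in I_j$,
  and let $\lambda_n$, $e_n$, and $G_n$ correspond to this triple.
  Since $e_{n+1}=(e_n,\dots,e_n,0)$, formula~(\ref{eq:Theta}) shows
  that the vector $e=\Theta_ne_n$ does not depend on $n\geq j$. By
  (\ref{eq:R}) and~(\ref{eq:wM}),
  \begin{displaymath}
    \bigl\lvert\lambda_{n+1}(R_{n+1}x)-\lambda_n(R_nx)\bigr\rvert
    \leq\frac{1}{M_n}\sum_{s=1}^{M_n}\frac{1}{2^sw_n}\leq 2^{-n}.
  \end{displaymath}
  Hence $\lambda_n(R_nx)$ converges to a scalar $\lambda$ with
  \begin{equation}\label{eq:lambda}
    \abs{\lambda-(R_jx)_i}\leq 2^{1-j}.
  \end{equation}
  We will show that $\lambda e\in\iM$.

  Let $b\geq j$. Let $\alpha_{b+1}\in\iR_{b+1}$ be the rule obtained
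  from the test matrix~$G_b$, and for $n>b$ let $\alpha_{n+1}$ be the
  successor of~$\alpha_n$. Denote the output of $\alpha_n$ by $\psi_n$
  and its bounds by $(A_n,B_n)$. By (a), (\ref{eq:amplify}),
  and~(\ref{eq:test}),
  \begin{equation}\label{eq:bounds}
    \norm{A_n}_*\leq\norm{A_{b+1}}_*+2\quad\text{and}\quad
    \norm{B_n}_*\leq 4\qquad(n>b).
  \end{equation}
  The essential point is that the second estimate is independent
  of~$b$. Put
  \begin{displaymath}
    y_{b,n}=\Theta_n\psi_n(R_nx),\qquad n>b.
  \end{displaymath}

  \emph{Step 1: for fixed $b$, $\dist(y_{b,n},\iM)\to 0$ as
    $n\to\infty$.} Let $A=\alpha_n(R_nx)$, and write $A=f(t_n)$ with
  $f\in\mathcal F_n$. Then $f(T_n)=\rho_n(A)$, so (\ref{eq:rho}) gives
  \begin{displaymath}
    f(T_n)x=y_{b,n}+\sum_{m\geq n}A^{[m+1]}d_mx.
  \end{displaymath}
  By Lemma~\ref{l:dominate}, the last sum has norm at most
  $C\norm{A_n}_*\tau_n(x)$, which tends to zero by~(\ref{eq:bounds}).
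  By~(\ref{eq:eta}), $f(T_n)x$ is within $2^{-n}C^2\norm{x}$ of the
  vector $f(T)x\in\iM$.

  \emph{Step 2: $\norm{y_{b,n}-y_{b,b+1}}\leq 4C\tau_b(x)+2^{-b}C$ for
    all $n>b$.} Let $m>b$. Since $\psi_{m+1}$ is $\eps_m$-close
  to~$\psi_m'$, conditions (b) and (c) show that $y_{b,m+1}$ is within
  $2^{-m}C$ of $\Theta_{m+1}\psi_m'(R_{m+1}x)$. By (\ref{eq:R})
  and~(\ref{eq:Theta}), the latter vector equals $y_{b,m}+g_m$, where
  $g_m$ is the function on $L_m$ given by
  \begin{displaymath}
    g_m(s)=2^sw_m\biggl[\psi_m\Bigl(R_mx+\frac{(d_mx)(s)}{2^sw_m}\Bigr)
    -\psi_m(R_mx)\biggr].
  \end{displaymath}
  Since $B_m$ controls~$\psi_m$, the weights cancel and we get
  $\abs{g_m}\leq B_m'\abs{d_mx}$. Now sum over $b<m<n$, and use
  Lemma~\ref{l:dominate} and~(\ref{eq:bounds}).

  \emph{Step 3: $y_{b,b+1}\to\lambda e$ as $b\to\infty$.} Write
  $M=M_b$, $G=G_b$, $d=d_bx$, and $v=R_{b+1}x$. By (b) and~(c),
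  $y_{b,b+1}$ is within $2^{-b}C$ of $\Theta_{b+1}G^\sharp v$. Let
  $\xi_b=\lambda_b\bigl(v(M-1)\bigr)$. Then
  \begin{displaymath}
    \abs{\xi_b-\lambda_b(R_bx)}\leq\frac{1}{2^{M-1}w_b}
    \leq\frac{1}{Mw_b}\leq 2^{-b},
  \end{displaymath}
  so that $\xi_b\to\lambda$. As $(G^\sharp v)(M)=\xi_be_b$,
  formula~(\ref{eq:Theta}) gives
  \begin{displaymath}
    \Theta_{b+1}G^\sharp v=\xi_be+g,\quad\text{where }g=\Delta_bG^\sharp v.
  \end{displaymath}
  On the first copy of $I_b$ we have $g(1)=-2w_b\xi_be_b$.
  By~(\ref{eq:wM}), this part of $g$ has norm at most
  $2^{1-b}C\abs{\xi_b}$ in~$X$. For $2\leq s<M$ we have
  \begin{align*}
    g(s)&=2^sw_b\,G\bigl(v(s-1)-v(M-1)\bigr)\\
        &=2Gd(s-1)-2^{s-M+1}Gd(M-1).
  \end{align*}
  Thus the modulus of the remaining part of $g$ is at most $B\abs{d}$
  for a non-negative matrix $B$ with
  \begin{displaymath}
    \norm{B}_*\leq 2\norm{G}_*+\sum_{s<M}2^{s-M+1}\norm{G}_*\leq 8.
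  \end{displaymath}
  By Lemma~\ref{l:dominate}, this part has norm at most
  $8C\tau_b(x)$. Hence $\norm{g}\to 0$ as $b\to\infty$, which
  completes Step~3.

  Steps 1 and 2 imply that
  $\dist(y_{b,b+1},\iM)\leq 4C\tau_b(x)+2^{-b}C$. Letting
  $b\to\infty$ and using Step~3, we obtain $\lambda e\in\iM$.

  Since $x\neq 0$, we have $R_jx\neq 0$ for some~$j$. The norms
  $\norm{R_jx}$ are non-decreasing, because $R_jx$ is a component of
  $R_{j+1}x$. So, by~(\ref{eq:lambda}), for all sufficiently large $j$
  we can choose $i\in I_j$ with $\lambda\neq 0$. Note that $\lambda$
  does not depend on~$k$. As $k$ runs over~$I_j$, the vector
  $e=\Theta_je_j$ runs over a basis of~$\CC^{U_j}$. Therefore $\iM$
  contains $\CC^{U_j}$ for all large~$j$, and $\iM=X$.
\end{proof}

\section{Transitive operators in Banach spaces}\label{sec:spaces}

Condition~(\ref{eq:spread}) involves rearrangements only within the
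finite sets~$L_n$. This suggests the following weakening of
subsymmetry.

\begin{definition}\label{d:local}
  A normalized unconditional basis $(x_i)$ is \term{locally
    subsymmetric} if there are pairwise disjoint finite sets
  $F_l\subseteq\mathbb N$ with $\abs{F_l}\to\infty$ and a constant
  $C_0$ such that
  \begin{displaymath}
    \Bignorm{\sum_{i\in D}a_ix_{\pi(i)}}\leq
    C_0\Bignorm{\sum_{i\in D}a_ix_i}
  \end{displaymath}
  for all scalars~$a_i$, all finite sets $D\subseteq\bigcup_lF_l$, and
  all maps $\pi$ which for every $l$ take $D\cap F_l$ into $F_l$ in a
  strictly increasing way.
\end{definition}

A subsymmetric basis is uniformly equivalent to its subsequences
(see~\cite[Section~3.a]{Lindenstrauss:77}). So, after normalization,
it is locally subsymmetric: take successive intervals for the~$F_l$.

\begin{theorem}\label{t:main}
  Let $X$ be a separable real or complex Banach space which has a
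  complemented subspace with a locally subsymmetric basis. Then there
  is a quasinilpotent operator on $X$ with no non-trivial closed
  invariant subspaces.
\end{theorem}

The WOT-closed algebra generated by one operator is commutative, and
so it differs from $\iL(X)$. This gives the answer to the transitive
algebra problem for these spaces.

\begin{corollary}\label{c:algebra}
  If $X$ is as in Theorem~\ref{t:main}, then $\iL(X)$ has a proper
  WOT-closed transitive subalgebra, which may be chosen commutative.
\end{corollary}

Every transitive algebra is semi-transitive in the sense
of~\cite{Rosenthal:05}. Hence on none of these spaces can strict
semi-transitivity be relaxed to semi-transitivity in the density
theorem of that paper.

\begin{proof}[Proof of Theorem~\ref{t:main}]
  Write $X=Y\oplus Z$, where $Y$ has a locally subsymmetric basis
  $(x_i)$ with sets~$F_l$. By the theorem of Ovsepian and
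  Pe{\l}czy\'nski~\cite{Ovsepian:75}, every separable Banach space has
  a biorthogonal system in which the vectors have dense span, the
  functionals separate points, and both are uniformly bounded. Take
  such a system in $Z$ (it may be finite or empty), and join it to the
  basis of~$Y$, composing the functionals with the projections onto
  $Y$ and~$Z$. We get a system of the same kind in~$X$.

  We index this system by~$\Gamma$. Choose distinct integers $l(n)$
  with $\abs{F_{l(n)}}>\abs{L_n}$, and label $\abs{L_n}$ of the
  vectors $x_i$, $i\in F_{l(n)}$, by the elements of~$L_n$, in
  increasing order. Infinitely many vectors of the system remain, and
  we label them bijectively by $\Gamma\setminus\bigcup_nL_n$. Then
  (\ref{eq:spread}) follows from Definition~\ref{d:local}, the
  unconditionality of~$(x_i)$, and the boundedness of the projection
  onto~$Y$. If $X$ is complex, Theorem~\ref{t:matrix} completes the
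  proof.

  If $X$ is real, the same system satisfies the hypotheses of
  Theorem~\ref{t:matrix} in the complexification $X\oplus iX$. The
  matrix $T$ is real, so it leaves $X$ invariant. If $\iM\subseteq X$
  is a closed invariant subspace, then so is $\iM\oplus i\iM$, and
  therefore $\iM$ is $\{0\}$ or~$X$.
\end{proof}

Let us enumerate $\Gamma$ by $\mathbb N$ so that $I_0,L_0,P_0,L_1,\dots$
become successive intervals, each in its own order. Then every spread
is an increasing map, and we obtain the following.

\begin{corollary}\label{c:universal}
  There is a real $\mathbb N\times\mathbb N$ matrix which, with
  respect to every subsymmetric basis of a real or complex Banach
  space, defines a quasinilpotent transitive operator.
\end{corollary}

\begin{example}
  Corollary~\ref{c:universal} applies to $c_0$, to $\ell_p$ for
  $1\leq p<\infty$, and to all separable Orlicz and Lorentz sequence
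  spaces. Some of these Orlicz spaces are reflexive and have no
  complemented subspace isomorphic to any~$\ell_p$
  \cite[Section~4.c]{Lindenstrauss:77}. The corollary also applies to
  Schlumprecht's space~\cite{Schlumprecht:91}, which contains neither
  $c_0$ nor any~$\ell_p$.
\end{example}

\begin{example}
  Let $X$ be a separable rearrangement invariant function space on
  $[0,1]$ or $[0,\infty)$. Choose pairwise disjoint sets $E_{l,i}$ for
  $1\leq i\leq l<\infty$, with $E_{l,i}$ of measure $2^{-l}/l$. Their
  normalized indicator functions form an unconditional basic sequence
  on which permutations of $i$, made for each $l$ separately, act
  isometrically. This sequence is therefore locally subsymmetric.
  Averaging over the sets $E_{l,i}$ is a contractive projection onto
  its closed span \cite[Theorem~2.a.4]{Lindenstrauss:79}. Hence $X$
  has a transitive operator.
\end{example}

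\begin{example}
  Let $(x_i)$ be the unit vector basis of Tsirelson's space, in the
  form used in~\cite{Casazza:89}. This space contains no subsymmetric
  basic sequence, but its basis is locally subsymmetric. Indeed, let
  $F_l=\{i\mid 2^l<i\leq 2^{l+1}\}$. By the definition of the norm,
  $(x_i)_{i\in F_l}$ is $2$-equivalent to the unit vector basis
  of~$\ell_1^{2^l}$. Any normalized sequence $(y_l)$ with $y_l$
  supported in $F_l$ is equivalent to $(x_{2^{l+1}})$ with an absolute
  constant \cite[Chapter~II]{Casazza:89}. Consequently,
  \begin{displaymath}
    \Bignorm{\sum_l\sum_{i\in F_l}a_ix_i}\quad\text{and}\quad
    \Bignorm{\sum_l\Bigl(\sum_{i\in F_l}\abs{a_i}\Bigr)x_{2^{l+1}}}
  \end{displaymath}
  are uniformly comparable, and the second expression is unchanged by
  rearrangements within the~$F_l$. Local subsymmetry passes to the
  dual basis and to $p$-convexifications. So Tsirelson's space, its
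  dual, and its $p$-convexifications all have transitive operators.
\end{example}

On a non-separable space no single operator is transitive, but the
transitive algebra problem is still meaningful.

\begin{corollary}
  Let $Z$ be any non-zero Banach space, and let $X=c_0(Z)$ or
  $X=\ell_p(Z)$ with $1\leq p<\infty$. Then there is a non-scalar
  operator on $X$ whose commutant is transitive. This commutant is a
  proper WOT-closed subalgebra of $\iL(X)$.
\end{corollary}

\begin{proof}
  Let $E$ stand for $c_0$ or~$\ell_p$. Elementary matrices act on $X$
  as contractions, so $T$ defines a non-scalar operator on~$X$. Let
  $\iM$ be a closed subspace invariant under its commutant, and let
  $0\neq(z_n)\in\iM$. Choose $z^*\in Z^*$ so that
  $x=\bigl(z^*(z_n)\bigr)$ is a non-zero vector in~$E$. For each
  $z\in Z$ the operator $(y_n)\mapsto\bigl(z^*(y_n)z\bigr)$ commutes
  with~$T$, hence $x\otimes z\in\iM$. Since $T$ is transitive on~$E$,
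  it follows that $E\otimes z\subseteq\iM$. Thus $\iM=X$.
\end{proof}

\begin{remark}
  The word ``complemented'' cannot be omitted from
  Theorem~\ref{t:main}. By~\cite{Argyros:12}, $\ell_2$ embeds into a
  separable space on which every operator is a scalar multiple of the
  identity plus a compact operator, and such operators are
  intransitive~\cite{Aronszajn:54}. We do not know whether an
  unconditional basis alone guarantees the existence of a transitive
  operator.
\end{remark}

\end{document}
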